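\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{q}{Question}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Fix}{\mathrm{Fix}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The standard map has a unique measure of maximal entropy\\ for every $k\geq 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

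\begin{document}
\maketitle

\begin{abstract}
We prove that the standard map $(x,y)\mapsto(2x-y+k\sin 2\pi x,\,x)$ has a unique measure of maximal entropy (m.m.e.) for every $k\geq 1$. This measure is Bernoulli and exponentially mixing, and these properties are $C^2$-robust. Uniqueness was previously known for sufficiently large $k$. We show that all ergodic measures with entropy above $\log 3$ are homoclinically related, and that $\log 2$ suffices when $k\geq 5/4$. The earlier threshold was $\frac{599}{600}\log k$. We also prove that the topological entropy is $\log 4k+O(1/k)$, and we compute the limit of the m.m.e. as $k\to+\infty$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The chaotic part of a dynamical system may split into many independent pieces. One would like to know whether a single piece dominates, and how much complexity the others can have.

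A classical test case is the standard map. On $\T^2=\R^2/\Z^2$ it is the area preserving diffeomorphism
\[
f_k(x,y)=(2x-y+k\sin(2\pi x),\,x),\qquad k\in\R .
\]
The translation by $(\frac12,\frac12)$ conjugates $f_k$ to $f_{-k}$, so we only consider $k>0$. Then $o=(0,0)$ is a saddle fixed point.

Much of what is known concerns large $k$. Duarte \cite{duarte} constructed horseshoes with entropy $\log 4k+o(1)$; see also Knill \cite{knill} for lower bounds on the entropy. For generic large $k$ these horseshoes are accumulated by elliptic islands \cite{duarte,gorodetski}, so that $f_k$ is not transitive. Two recent preprints settle Sinai's conjecture for large parameters: \cite{openai} shows that the area has positive entropy, and Slijep\v{c}evi\'c \cite{slij} shows that this entropy is $\log k+O(1)$.

In this paper we show that one piece dominates for every $k\geq1$, and that the entropy of the others is bounded independently of $k$.

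\subsection*{Measures of maximal entropy and main results}

An invariant probability measure $\mu$ of a diffeomorphism $f$ is a \textbf{measure of maximal entropy} (\textbf{m.m.e.}) when $h_\mu(f)=\htop(f)$. Every $C^\infty$ diffeomorphism has one, by Newhouse \cite{newhouse}. On surfaces and with positive entropy, Buzzi, Crovisier and Sarig \cite{bcs} proved that there are finitely many ergodic ones, and only one if $f$ is transitive.

Obata \cite{obata} proved that $f_k$ has a unique m.m.e., which is Bernoulli, when $k$ is large enough, and that $C^2$-close maps have at most one. His constants are not optimized; as written, the proof needs $k>(4\pi)^{3600}>10^{3957}$. General theorems have since supplied existence for the nearby maps \cite{burguet} and exponential mixing \cite{spr}. See also \cite{ltty,blt} for perturbations and products of standard maps with large parameters. As far as we know, the range of parameters had not been extended. We prove the following.

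\begin{maintheorem}\label{thm.A}
For every $k\geq1$, the standard map $f_k$ has a unique m.m.e. $\mu_k$. It is Bernoulli, and exponentially mixing for H\"older observables. Every $g\in\mathrm{Diff}^2(\T^2)$ that is $C^2$-close enough to $f_k$ also has exactly one m.m.e., with the same properties.
\end{maintheorem}

The main step in \cite{obata} is that, for large $k$, ergodic measures whose exponents exceed $\frac{599}{600}\log k$ in absolute value are homoclinically related. This applies in particular to measures with entropy above $\frac{599}{600}\log k$. We replace this entropy threshold by a constant. Throughout the paper we put
\[
d=d(k)=\begin{cases}3&\text{if }1\leq k<5/4,\\ 2&\text{if }k\geq 5/4.\end{cases}
\]

\begin{maintheorem}\label{thm.B}
Let $k\geq1$. Every ergodic measure of $f_k$ with entropy larger than $\log d$ is homoclinically related to the fixed point $o$.
\end{maintheorem}

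This gives uniqueness for measures whose entropy is far from maximal. Let $\lambda^+$ denote the top Lyapunov exponent.

\begin{corollary}\label{cor.eq}
Let $k\geq1$.
\begin{enumerate}
\item A H\"older potential $\varphi$ with $\sup\varphi-\inf\varphi<\htop(f_k)-\log d$ has a unique equilibrium state, which is Bernoulli. For $k\geq3/2$ this covers every H\"older $\varphi$ with $\sup\varphi-\inf\varphi\leq\log(2k-2)$.
\item If the set $E_k=\{p\in\T^2:\lambda^+(p)>\log d\}$ has positive area, then the normalized area on $E_k$ is ergodic, and in fact Bernoulli.
\end{enumerate}
\end{corollary}

The counting argument behind Theorem \ref{thm.B} also shows that Duarte's lower bound is asymptotically sharp, and it identifies the limit of $\mu_k$.

\begin{maintheorem}\label{thm.C}
The following holds.
\begin{enumerate}
\item \textbf{Entropy:} for every $k\geq1$ we have $4k-4<\exp\htop(f_k)\leq4k+16$.
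\item \textbf{Limit of the m.m.e.:} in the weak$^*$ topology,
\[
\lim_{k\to+\infty}\mu_k=\frac{\pi^2}{4}\,|\cos(2\pi x)\cos(2\pi y)|\,dx\,dy .
\]
\end{enumerate}
\end{maintheorem}

Obata proved that the Hausdorff dimension $\dim_H(\mu_k)$ tends to $2$, and asked whether it stays below $2$ \cite[Question 5]{obata}. The next statement answers this. It is the only one that relies on the preprint \cite{slij}.

\begin{corollary}\label{cor.dim}
For every large enough $k$ we have $\dim_H(\mu_k)<2$.
\end{corollary}

\subsection*{Comments and strategy of the proof of Theorem \ref{thm.A}}

As in \cite{obata}, we use the criterion of \cite{bcs}, which reduces uniqueness to homoclinic relations, and we obtain these by crossing long horizontal and vertical curves. In \cite{obata} the long curves come from quantitative Pesin theory, which is why large exponents are needed. We argue instead that short unstable manifolds can carry only little entropy.

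A lifted orbit is a solution of a second order recurrence. Project the iterates of a lifted unstable manifold to the first coordinate. If one projection is long enough, then a later iterate crosses a fixed square, and so it meets $W^s(o)$. Otherwise we enlarge the projections to a sequence of intervals, which we call a block. A block isolates the solutions of the recurrence even in the complex domain. Its periodic orbits can therefore be counted by deforming the recurrence to the uncoupled equations $\sin 2\pi x_n=0$. There are at most $d$ solutions per unit of time, which gives Theorem \ref{thm.B}. For uniqueness it remains to check that $\htop(f_k)>\log3$. Robustness and exponential mixing then follow from \cite{burguet,bly,spr}. No step is computer assisted.

Several ideas come from earlier work. The deformation is a complex version of the anti-integrable limit of Aubry and Abramovici \cite{aubry}. Blocks are related to the sub- and supersolutions of Angenent \cite{angenent}. Bounding entropy by counting complex periodic points is familiar from polynomial automorphisms \cite{fm}, and Lemma \ref{lem.transverse} is a variant of \cite[Lemma 6.4]{bls}.

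The picture of one global homoclinic class together with classes confined to bounded regions goes back to Addas-Zanata \cite{addas}. Crovisier, Garc\'ia-Sassi, Lima and Tal \cite{cglt} recently proved uniqueness of the m.m.e. for a factor that collapses the bounded regions, in relative pseudo-Anosov isotopy classes. Their theorem does not bound the entropy of the collapsed classes, and such a bound is what uniqueness for $f_k$ itself requires.

\subsection*{Questions and remarks}

Our method compares $\htop(f_k)$ with the logarithm of a degree, so it cannot reach small parameters, where the entropy is close to zero.

\begin{q}
Is the m.m.e. of $f_k$ unique for every $0<k<1$?
\end{q}

We do not claim that the constant in Theorem \ref{thm.B} is optimal.

\begin{q}
What is the smallest constant that can replace $\log 2$ in Theorem \ref{thm.B} for all large $k$?
\end{q}

\subsection*{Organization of the paper}

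Section \ref{sec.prel} states the results we quote and fixes coordinates. Blocks are studied in Section \ref{sec.blocks}. We prove Theorem \ref{thm.B} in Section \ref{sec.hom}, Theorem \ref{thm.A} and Corollary \ref{cor.eq} in Section \ref{sec.A}, and Theorem \ref{thm.C} and Corollary \ref{cor.dim} in Section \ref{sec.C}.

\section{Preliminaries}\label{sec.prel}

\subsection{Homoclinic relations and equilibrium states}

Let $f$ be a $C^2$ diffeomorphism of a closed surface. By Ruelle's inequality, an ergodic measure with positive entropy is \textbf{hyperbolic}: it has one positive and one negative exponent. For ergodic hyperbolic measures, write $\mu\preceq\nu$ if there are sets $X,Y$ with $\mu(X),\nu(Y)>0$ such that $W^u(x)$ and $W^s(y)$ have a transverse intersection for all $x\in X$ and $y\in Y$. The measures are \textbf{homoclinically related} if $\mu\preceq\nu$ and $\nu\preceq\mu$. This is an equivalence relation \cite[Proposition 2.11]{bcs}. We identify a saddle periodic orbit with the invariant measure it carries.

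A \textbf{horseshoe} is an infinite, transitive, locally maximal and totally disconnected hyperbolic set. We use three classical facts about a horseshoe $\Lambda$ and a point $p\in\Lambda$ of period $q$, with orbit $\cO(p)$. The point $p$ has transverse homoclinic points. The closure of $W^u(\cO(p))$ contains $\Lambda$. For every $j\geq1$,
\begin{equation}\label{eq.periodic}
\htop(f|_\Lambda)=\lim_{N\to+\infty,\ jq\,\mid\, N}\ \frac1N\log\#\Fix(f^N|_\Lambda).
\end{equation}

\begin{theorem}[Katok \cite{katok}; see Theorem 2.12 in \cite{bcs}]\label{thm.katok}
Let $\mu$ be ergodic with positive entropy, let $\varepsilon>0$, and let $\mathcal V$ be a weak$^*$ neighborhood of $\mu$. There is a horseshoe $\Lambda$ with $\htop(f|_\Lambda)>h_\mu(f)-\varepsilon$ such that every ergodic measure on $\Lambda$ lies in $\mathcal V$ and is homoclinically related to $\mu$.
\end{theorem}

An \textbf{equilibrium state} of a potential $\varphi$ is an invariant probability measure maximizing $h_\mu(f)+\int\varphi\,d\mu$. The \textbf{geometric potential} is $-\log\|Df|_{E^u}\|$, with value $-\infty$ where $E^u$ is not defined. By Ruelle's inequality, an ergodic measure with $h_\mu(f)=\lambda^+(\mu)>0$ is an equilibrium state of it.

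\begin{theorem}[Corollary 3.3 in \cite{bcs}]\label{thm.bcs}
Let $\varphi$ be H\"older or the geometric potential, and let $\cO$ be a saddle periodic orbit. At most one ergodic hyperbolic equilibrium state of $\varphi$ is homoclinically related to $\cO$. If it exists, it is isomorphic to the product of a Bernoulli shift and a cyclic permutation whose order divides $\#\cO$.
\end{theorem}

Write $\|Df\|=\max_p\|Df(p)\|$. The next statement collects results for maps with large entropy.

\begin{theorem}\label{thm.large}
Suppose that $\htop(f)>\frac12\log\max\{\|Df\|,\|Df^{-1}\|\}$.
\begin{enumerate}
\item The topological entropy is continuous at $f$ in the $C^2$ topology \cite[Corollary 2]{burguet}. In particular the hypothesis is $C^2$-open.
\item If $f$ has a unique m.m.e., then every $C^2$-close $g$ has exactly one \cite[Theorem A]{bly}.
\item If moreover the m.m.e. of $f$ is homoclinically related to a saddle orbit $\cO$, then the m.m.e. of every $C^2$-close $g$ is homoclinically related to the continuation of $\cO$ (item 1 and \cite[Theorem D]{bly}).
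\item A mixing m.m.e. of $f$ is exponentially mixing for H\"older observables \cite[Sections 1.3 and 1.5]{spr}.
\end{enumerate}
\end{theorem}

\subsection{The standard map as a recurrence}

From now on $k\geq1$ and $f=f_k$. We multiply the coordinates by $4$, so that the zeros of the sine become the even integers and its critical points become the odd integers. Put
\[
\kappa=4k,\qquad \Phi(x)=2x+\kappa\sin\frac{\pi x}{2},\qquad F(x,y)=(\Phi(x)-y,\,x).
\]
Thus $\kappa\geq4$, and $\kappa\geq5$ when $d=2$. The map $F$ lifts $f$ through the covering $\Pi(x,y)=(x/4,y/4)\bmod\Z^2$. For $v\in4\Z^2$ we have
\[
F(Z+v)=F(Z)+Av,\qquad A=\begin{pmatrix}2&-1\\1&0\end{pmatrix},\qquad (A-\mathrm{Id})^2=0 .
\]
The involution $R(x,y)=(y,x)$ conjugates $F$ to $F^{-1}$, and $f$ to $f^{-1}$.

Write $F^n(Z)=(x_n(Z),x_{n-1}(Z))$. In this way the orbits of $F$ are the real solutions of
\begin{equation}\label{eq.rec}
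x_{n-1}+x_{n+1}=\Phi(x_n),\qquad n\in\Z .
\end{equation}
A \textbf{translation} is a sequence $\tau_n=a+bn$ with $a,b\in4\Z$. Two points have the same image under $\Pi$ exactly when their orbits differ by a translation. So $\Pi(Z)$ is fixed by $f^N$ exactly when $x_{n+N}(Z)=x_n(Z)+\tau_n$ for some translation $\tau$.

Let $\Per_N$ be the set of saddle fixed points of $f^N$ that are not among the $16$ points of $\Pi(\Z^2)$.

\section{Estimates on the number of periodic orbits in a block}\label{sec.blocks}

In this section we construct blocks (Lemma \ref{lem.completion}) and bound the number of periodic orbits they contain (Proposition \ref{prop.count}).

\subsection{Walls and blocks}

An \textbf{integer interval} is a compact interval with distinct integer endpoints. For $e\in\Z$ and $y\in\R$ we have $\re\Phi(e+iy)=2e+\kappa\sin\frac{\pi e}2\cosh\frac{\pi y}2$. As $y$ varies, this fills the set
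\[
V(e)=\begin{cases}\{2e\}&\text{if $e$ is even},\\ [2e+\kappa,+\infty)&\text{if }e\equiv1\pmod4,\\ (-\infty,2e-\kappa]&\text{if }e\equiv3\pmod4.\end{cases}
\]
In particular $\Phi(e)\in V(e)$.

\begin{definition}
An integer $e$ is a \textbf{wall} for an interval $S$ if $V(e)\cap\inte S=\emptyset$. Let $J=(J_n)_{n\in\Z}$ be a sequence of integer intervals, and put $S_n(J)=J_{n-1}+J_{n+1}$.
\begin{itemize}
\item $J$ is a \textbf{block} if, for every $n$, both endpoints of $J_n$ are walls for $S_n(J)$.
\item $J$ is \textbf{tight} if, for every $n$, no integer in $\inte J_n$ is a wall for $S_n(J)$.
\end{itemize}
\end{definition}

An integer that is not a wall for $S$ is not a wall for any larger interval.

We call the intervals $[m-1,m+1]$ with $m\in4\Z$ \textbf{rising}. Every integer interval of length at least $5$ contains one. A \textbf{gate} is a rising interval if $d=3$, and an integer interval of length $1$ if $d=2$. An integer interval is \textbf{short} if its interior contains no gate.

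When $d=3$, a short interval lies in $[m-1,m+5]$ for some $m\in4\Z$, so it has length at most $6$. When $d=2$, it has length at most $2$. In both cases
\begin{equation}\label{eq.even}
\text{a short interval contains at most $d$ even integers.}
\end{equation}

\begin{lemma}\label{lem.wall}
If $S$ is the sum of two short intervals, then every gate has an endpoint that is a wall for $S$.
\end{lemma}

\begin{proof}
Let $d=3$, so that $S$ has length at most $12$. If $m\in4\Z$ and neither $m-1$ nor $m+1$ is a wall, then $\min S<2m-2-\kappa$ and $\max S>2m+2+\kappa$. The length of $S$ then exceeds $4+2\kappa\geq12$, a contradiction.

Let $d=2$, so that $S$ is an integer interval of length at most $4$. Let $e$ be the even endpoint of the gate and $e'$ the odd one. If $e$ is not a wall, then the integer $2e$ lies in $\inte S$, and hence $\inte S\subset(2e-3,2e+3)$. The distance from $2e$ to $V(e')$ is at least $\kappa-2\geq3$. So $e'$ is a wall.
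\end{proof}

\begin{lemma}\label{lem.completion}
Let $J$ be a tight sequence of short intervals. There is a tight block $\widehat J$ of short intervals with $J_n\subset\widehat J_n$ for all $n$. If $J_{n+N}=J_n+\tau_n$ for all $n$ and some translation $\tau$, then $\widehat J_{n+N}=\widehat J_n+\tau_n$ for all $n$.
\end{lemma}

\begin{proof}
Put $J^0=J$. Obtain $J^{r+1}_n$ from $J^r_n$ by moving outwards, by one unit, each endpoint that is not a wall for $S_n(J^r)$.

Suppose that $J^r$ is tight and consists of short intervals. An integer in $\inte J_n^{r+1}$ either lies in $\inte J_n^r$ or is an endpoint that was moved. In both cases it is not a wall for $S_n(J^r)$. By Lemma \ref{lem.wall}, $J_n^{r+1}$ is short. Since $S_n(J^r)\subset S_n(J^{r+1})$, the sequence $J^{r+1}$ is tight.

For fixed $n$ the intervals $J_n^r$ increase and have bounded length, so they are eventually equal to some $\widehat J_n$. Taking $r$ so large that the intervals of indices $n-1,n,n+1$ no longer change, we see that $\widehat J$ is a tight block.

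Finally, $V(e+\tau_n)=V(e)+2\tau_n$ and $\tau_{n-1}+\tau_{n+1}=2\tau_n$. Hence the construction commutes with adding a translation. It also commutes with shifting the index, and the last assertion follows.
\end{proof}

\subsection{Counting in the complex domain}

We use the following form of Rouch\'e's theorem (see \cite[Chapter 1]{ay}). Let $\Omega\subset\C^N$ be a bounded domain, and consider a continuous path of entire maps $\C^N\to\C^N$ without zeros on $\partial\Omega$. Then each map has finitely many zeros in $\Omega$, each zero has multiplicity at least one, and the sum of the multiplicities is constant along the path.

\begin{proposition}\label{prop.count}
Let $N\geq3$, let $\tau$ be a translation, and let $J$ be a block with $J_{n+N}=J_n+\tau_n$ for all $n$. The number of points $Z\in\Pi^{-1}(\Per_N)$ such that
\[
x_n(Z)\in J_n\quad\text{and}\quad x_{n+N}(Z)=x_n(Z)+\tau_n\qquad\text{for all }n
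\]
is at most $\prod_{n=1}^N\#(J_n\cap2\Z)$.
\end{proposition}

\begin{proof}
Write $S_n=S_n(J)$, and let $(x_n)$ be the orbit of such a point. Suppose that some $x_n$ is an endpoint of $J_n$. Then $x_{n-1}+x_{n+1}=\Phi(x_n)\notin\inte S_n$, so $x_{n-1}$ and $x_{n+1}$ are endpoints of $J_{n-1}$ and $J_{n+1}$. By induction the whole orbit is integer, which the definition of $\Per_N$ excludes. Hence $x_n\in\inte J_n$ for all $n$.

For $z=(z_1,\dots,z_N)\in\C^N$ put $z_0=z_N-\tau_0$ and $z_{N+1}=z_1+\tau_1$. Let $\sigma_n$ be the midpoint of $S_n$. For $s,t\in[0,1]$ define $H^{s,t}:\C^N\to\C^N$ by
\[
H^{s,t}_n(z)=\kappa\sin\frac{\pi z_n}2+t\,(2z_n-w_n),\qquad w_n=(1-s)\sigma_n+s(z_{n-1}+z_{n+1}).
\]
Consider the domain
\[
\Omega=\{z:\ \re z_n\in\inte J_n\text{ and }|\im z_n|<L\text{ for }1\leq n\leq N\}.
\]
On $\overline\Omega$ we have $|2z_n-w_n|\leq C+4L$, with $C$ independent of $s$ and $L$. Fix $L$ with $\kappa\sinh(\pi L/2)>C+4L$.

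The points we are counting give distinct zeros of $H^{1,1}$ in $\Omega$. These zeros are nondegenerate. Indeed, a vector in the kernel of the derivative is an $N$-periodic solution of the linearization of \eqref{eq.rec}, and $1$ is not an eigenvalue of $DF^N(Z)$. Take any finite number $b$ of these zeros. By the implicit function theorem, we can fix $s<1$ such that $H^{s,1}$ has at least $b$ zeros in $\Omega$.

We claim that $H^{s,t}$ has no zero on $\partial\Omega$ for $0<t\leq1$. Let $z\in\partial\Omega$. If $|\im z_n|=L$ for some $n$, then $|\sin(\pi z_n/2)|\geq\sinh(\pi L/2)$, so $H_n^{s,t}(z)\neq0$. Otherwise $e=\re z_n$ is an endpoint of $J_n$ for some $n$. Since $s<1$, we have $\re w_n\in\inte S_n$, and so $\re w_n\notin V(e)$. Now
\[
\re H_n^{s,t}(z)=\kappa\sin\frac{\pi e}2\cosh\frac{\pi\im z_n}2+t\,(2e-\re w_n).
\]
If $e$ is even, the first term vanishes and the second does not. If $e\equiv1\pmod 4$, the first term is at least $\kappa$ and the second is larger than $-\kappa$. If $e\equiv3\pmod4$, the first term is at most $-\kappa$ and the second is smaller than $\kappa$. This proves the claim.

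Thus $H^{s,t}$ has at least $b$ zeros in $\Omega$, counted with multiplicity, for every $t\in(0,1]$. The zeros of $H^{s,0}$ in $\overline\Omega$ are the points of $\prod_{n=1}^N(J_n\cap2\Z)$, and they are nondegenerate. For small $t$, every zero of $H^{s,t}$ in $\overline\Omega$ is close to one of these points. Near each of them there is exactly one zero in $\C^N$, and it is simple. Therefore $b\leq\prod_{n=1}^N\#(J_n\cap2\Z)$.
\end{proof}

\section{Homoclinic relation for measures with large entropy}\label{sec.hom}

This section proves Theorem \ref{thm.B}. Let $p$ be a saddle periodic point, let $P$ be a lift of $p$, and let $W$ be the lift of $W^u(p)$ through $P$. We say that $p$ is \textbf{trapped} if none of the intervals $x_n(W)$, $n\in\Z$, contains a gate. This does not depend on the choice of $P$.

If an interval $I$ contains no gate, then it is bounded. Its \textbf{hull} is the smallest integer interval whose interior contains $I$. By minimality, every integer in the interior of the hull belongs to $I$. Hence the hull is short.

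\subsection{Trapped points}

\begin{proposition}\label{prop.trapped}
If a horseshoe $\Lambda$ contains a trapped periodic point, then $\htop(f|_\Lambda)\leq\log d$.
\end{proposition}

\begin{proof}
Let $p\in\Lambda$ be trapped, of period $q$, with $P$ and $W$ as above. Let $J_n$ be the hull of $x_n(W)$. The sequence $J$ is tight. Indeed, an integer $e\in\inte J_n$ equals $x_n(Z)$ for some $Z\in W$, and then
\[
\Phi(e)=x_{n-1}(Z)+x_{n+1}(Z)\in V(e)\cap\inte S_n(J).
\]
Let $\widehat J$ be the block given by Lemma \ref{lem.completion}. The closure $K$ of $W$ satisfies $x_n(K)\subset\widehat J_n$ for all $n$. In particular $K$ is compact, so $\Pi(K)$ contains the closure of $W^u(p)$. Therefore
\begin{equation}\label{eq.cover}
\Lambda\subset\bigcup_{j=0}^{q-1}f^j(\Pi(K)).
\end{equation}

Let $N\geq3$ be a multiple of $q$. Put $v=F^N(P)-P\in4\Z^2$ and $\tau_n=x_{n+N}(P)-x_n(P)$. Since $F^N(W)=W+v$, we have $J_{n+N}=J_n+\tau_n$, and the same holds for $\widehat J$. Moreover, the map $G=F^N-v$ preserves $K$.

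Suppose that $Z\in K$ projects to a fixed point of $f^N$. Then $G(Z)=Z+w$ with $w\in4\Z^2$, and
\[
G^j(Z)=Z+\sum_{i=0}^{j-1}A^{Ni}w=Z+jw+N\frac{j(j-1)}2(A-\mathrm{Id})w .
\]
This sequence stays in $K$, so $w=0$. That is, $x_{n+N}(Z)=x_n(Z)+\tau_n$ for all $n$.

By Proposition \ref{prop.count} and \eqref{eq.even}, the set $\Pi(K)$ contains at most $d^N$ points of $\Per_N$. By \eqref{eq.cover} we get $\#\Fix(f^N|_\Lambda)\leq q(d^N+16)$, and \eqref{eq.periodic} concludes the proof.
\end{proof}

\subsection{Points that are not trapped}

Let $Q=[-1,1]^2$. A \textbf{horizontal crossing} is an arc with one endpoint in $\{-1\}\times(-1,1)$, the other in $\{1\}\times(-1,1)$, and all other points in $\inte Q$.

\begin{lemma}\label{lem.crossing}
If a saddle periodic point $p$ is not trapped, then there is a horizontal crossing $\gamma$ with $\Pi(\gamma)\subset W^u(f^j(p))$ for some $j$.
\end{lemma}

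\begin{proof}
We use two observations about a compact arc $\Gamma$. First, if $x_n(\Gamma)$ contains an integer interval $T$, then we can replace $\Gamma$ by a subarc whose endpoints are sent by $x_n$ to the two endpoints of $T$, and whose other points are sent into $\inte T$. We call this \emph{trimming}. The second observation is the following.
\begin{itemize}
\item[$(*)$] If $\Phi(x_n(\Gamma))$ contains an integer interval of length $a$, and $x_{n-1}(\Gamma)$ lies in an integer interval of length $b<a$, then $x_{n+1}(\Gamma)$ contains an integer interval of length $a-b$.
\end{itemize}
Indeed, call the two intervals $[u,u+a]$ and $[u',u'+b]$. By \eqref{eq.rec}, $x_{n+1}$ takes on $\Gamma$ a value at most $u-u'$ and a value at least $u+a-u'-b$.

Choose a compact arc $\Gamma\subset W$ such that some $x_n(\Gamma)$ contains a gate. The diameter of $F^n(\Gamma)$ tends to $0$ as $n\to-\infty$, so there is a smallest such $n$. Then $x_{n-1}(\Gamma)$ lies in a short interval, namely its hull. Trim $\Gamma$ so that $x_n(\Gamma)$ is a gate.

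We claim that, after increasing $n$ and trimming further,
\begin{equation}\label{eq.goal}
x_n(\Gamma)\text{ is rising, and }x_{n-1}(\Gamma)\text{ lies in an integer interval of length at most }6.
\end{equation}
If $d=3$ this already holds. Let $d=2$, so that $\kappa\geq5$. The image of a gate under $\Phi$ contains an integer interval of length $3$, because the value at the even endpoint is an integer and the two endpoint values differ by at least $\kappa-2$. We apply $(*)$ three times, trimming after each step.
\begin{enumerate}
\item With $a=3$ and $b=2$, we can make $x_{n+1}(\Gamma)$ a gate.
\item With $a=3$ and $b=1$, we can make $x_{n+2}(\Gamma)$ an integer interval $T$ of length $2$.
\item Modulo $4$, either $T=[1,3]$, or $T$ contains $[0,1]$ or $[-1,0]$. The images of these three intervals contain $[1,7]$, $[0,7]$ and $[-7,0]$ respectively. With $a=6$ and $b=1$, we find that $x_{n+3}(\Gamma)$ contains an integer interval of length $5$. So we can make it rising.
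\end{enumerate}
This gives \eqref{eq.goal} at time $n+3$.

Assume \eqref{eq.goal}. The image of a rising interval $[m-1,m+1]$ contains $[2m-6,2m+6]$. By $(*)$ with $a=12$ and $b=6$, we can make $x_{n+1}(\Gamma)$ rising. Then a translate $\gamma'$ of $F^{n+1}(\Gamma)$ by a vector of $4\Z^2$ lies in $Q$ and joins its vertical sides.

Along $\gamma'$, the function $\Phi(x)-y$ goes from a value at most $-5$ to a value at least $5$. Trim $\gamma'$ so that this function runs over $[-1,1]$. On the trimmed arc we have $|\Phi(x)|\leq2<|\Phi(\pm1)|$, hence $|x|<1$. So $\gamma=F(\gamma')$ is a horizontal crossing.
\end{proof}

\begin{lemma}\label{lem.origin}
The fixed point $o$ is not trapped.
\end{lemma}

\begin{proof}
Take $P=(0,0)$. Then $W=-W$, so if $o$ were trapped we would have $x_n(W)\subset(-1,1)$ for all $n$. The unstable direction is spanned by $(\lambda,1)$ with $\lambda>1$, so some orbit in $W$ has $0<x_{-1}<x_0$. Since
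\[
x_{n+1}-x_n=x_n-x_{n-1}+\kappa\sin\frac{\pi x_n}2
\]
and the last term is positive when $x_n\in(0,1)$, induction gives $x_{n+1}-x_n\geq x_0-x_{-1}$ for all $n\geq0$. This contradicts $x_n<1$.
\end{proof}

\subsection{Transversality}

The invariant manifolds of saddle periodic points of $f$ are real analytic. We use this to pass from topological crossings to transverse ones.

\begin{lemma}\label{lem.transverse}
Let $p$ be a periodic point of a horseshoe, and let $\eta$ be a regular real analytic arc. If an interior point of $\eta$ is an intersection with $W^u(p)$ of finite odd order, then $\eta$ has a transverse intersection with $W^u(p)$.
\end{lemma}

\begin{proof}
The map $f$ extends to a holomorphic automorphism of $\C^2/\Z^2$. Let $g$ be an iterate that fixes $p$. Choose holomorphic coordinates $(u,s)\in D\times D$ around $p$, compatible with complex conjugation, in which the local unstable and stable manifolds are $\{s=0\}$ and $\{u=0\}$. Here $D$ is a small disc, and $g^{-1}$ maps $\{s=0\}$ into itself.

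Replacing $\eta$ by a backward iterate under $g$, we may assume that the intersection is at a point $(u_0,0)$. If its order is $1$ we are done. Otherwise $\eta$ is locally a graph $s=a(u)$, where $a$ has a zero of odd order $m\geq3$ at $u_0$.

Take a transverse homoclinic point of $p$ on $\{u=0\}\setminus\{p\}$. Let $\Delta$ be the complexification of an arc of $W^u(p)$ through it, small enough to be disjoint from $\{s=0\}$. By the inclination lemma, for large $n$ the curve $g^n(\Delta)$ contains the graph of a holomorphic function $b_n:D\to D$, and $b_n\to0$ uniformly. The function $b_n$ is real on the real axis, and its real graph lies in $W^u(p)$.

The function $b_n$ has no zero, because $g^{-n}(\{s=0\})$ is disjoint from $\Delta$. So $-\log|b_n|$ is a positive harmonic function on $D$. The gradient estimate for such functions gives
\[
|b_n'|\leq C\,|b_n|\log\frac1{|b_n|}
\]
on a fixed neighborhood of $u_0$, with $C$ independent of $n$.

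Since $a$ changes sign at $u_0$, there are real points $u_n\to u_0$ with $a(u_n)=b_n(u_n)$. Put $\varepsilon_n=|b_n(u_n)|$, so that $0<\varepsilon_n\to0$. For some $c>0$ and all large $n$,
\[
|a'(u_n)|\geq c\,\varepsilon_n^{1-1/m}>C\varepsilon_n\log\frac1{\varepsilon_n}\geq|b_n'(u_n)| .
\]
The intersection above $u_n$ is therefore transverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Let $\mu$ be ergodic with $h_\mu(f)>\log d$. Theorem \ref{thm.katok} gives a horseshoe $\Lambda$ with entropy larger than $\log d$ whose periodic orbits are homoclinically related to $\mu$. Fix a periodic point $p\in\Lambda$. By Proposition \ref{prop.trapped} it is not trapped.

Lemmas \ref{lem.crossing} and \ref{lem.origin} give horizontal crossings $\gamma$ and $\gamma_0$ that project into $W^u(\cO(p))$ and $W^u(o)$ respectively. The arc $\eta=R(\gamma_0)$ projects into $W^s(o)$, and it separates the two vertical sides of $Q$ inside $Q$.

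The arcs $\gamma$ and $\eta$ are analytic, and neither contains an endpoint of the other. By analytic continuation, the set of accumulation points of $\gamma\cap\eta$ is open and closed in $\gamma$. It omits the endpoints, so it is empty and $\gamma\cap\eta$ is finite. At one of these points $\gamma$ passes from one side of $\eta$ to the other, so the order of that intersection is odd. By Lemma \ref{lem.transverse}, $W^u(\cO(p))$ has a transverse intersection with $W^s(o)$.

The set $R(\Lambda)$ is a horseshoe with the same entropy as $\Lambda$. So the same argument shows that $W^u(\cO(R(p)))$ has a transverse intersection with $W^s(o)$. Applying $R$, we find that $W^s(\cO(p))$ has a transverse intersection with $W^u(o)$. Hence $\cO(p)$ is homoclinically related to $o$, and so is $\mu$.
\end{proof}

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

We first bound the entropy from below. We then treat $f_k$, and afterwards its perturbations.

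\subsection*{A lower bound for the entropy}

\begin{proposition}\label{prop.lower}
Let $k\geq1$ and $\ell=\lfloor2k\rfloor$. Then $\exp\htop(f_k)\geq\max\{1+\sqrt6,\ 2\ell-2\}$.
\end{proposition}

\begin{proof}
For $c,c'\in2\Z$, say that an arc \emph{spans} $(c,c')$ if it lies in $[c-1,c+1]\times[c'-1,c'+1]$ and joins the vertical sides of this square. Evaluating $F$ at the endpoints of such an arc, we see that the first coordinate of its image covers
\[
\begin{array}{ll}
2c-c'+[-\kappa-1,\ \kappa+1]&\text{if }c\equiv0\pmod4,\\[2pt]
2c-c'+[-\kappa+3,\ \kappa-3]&\text{if }c\equiv2\pmod4.
\end{array}
\]
So the image contains an arc spanning $(2c-c'+j,\,c)$ for each even $j$ with $|j|\leq2\ell$ in the first case, and with $|j|\leq2\ell-4$ in the second. We choose these arcs with disjoint interiors and call them the children of the original arc.

Start from a segment spanning $(0,0)$. The length of its $n$-th image is at least twice the number of its descendants of generation $n$. By Yomdin's theorem \cite{yomdin}, the exponential growth rate of the length of a smooth curve under a $C^\infty$ map is at most the topological entropy. So it suffices to count descendants.

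Since $\ell\geq2$, we may keep only the children with $|j|\leq4$ in the first case and $j=0$ in the second. The transition matrix between the classes $(0,0)$, $(2,0)$, $(0,2)$ modulo $4$ is then
\[
\begin{pmatrix}3&2&0\\0&0&1\\2&3&0\end{pmatrix}.
\]
It is primitive, with characteristic polynomial $(t-1)(t^2-2t-5)$. This gives the bound $1+\sqrt6$.

Now keep all children. Give an arc the weight $\ell-1$ if $c\equiv0$, and the weight $\ell-2$ if $c\equiv2\pmod4$. In the first case there are $2\ell+1$ children, and at least $\ell$ of them have the larger weight. In the second case there are $2\ell-3$, and at least $\ell-2$ have the larger weight. The total weight of the children is therefore at least, respectively,
\begin{align*}
\ell(\ell-1)+(\ell+1)(\ell-2)&\geq(2\ell-2)(\ell-1),\\
(\ell-2)(\ell-1)+(\ell-1)(\ell-2)&=(2\ell-2)(\ell-2).
\end{align*}
Thus each generation multiplies the total weight by at least $2\ell-2$.
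\end{proof}

\subsection*{Uniqueness of the m.m.e.}

Let $k\geq1$. An m.m.e. exists by \cite{newhouse}, and almost every ergodic component of an m.m.e. is again one. Since $1+\sqrt6>3\geq d$, Proposition \ref{prop.lower} and Theorem \ref{thm.B} show that every ergodic m.m.e. is homoclinically related to $o$. By Theorem \ref{thm.bcs} there is only one. It is Bernoulli because $o$ is a fixed point.

\subsection*{Robustness and exponential mixing}

We check the hypothesis of Theorem \ref{thm.large}. Since $\det Df=1$, the Frobenius norm gives
\begin{equation}\label{eq.norm}
\|Df^{-1}\|=\|Df\|\leq\sqrt{(2\pi k+2)^2+2}<2\pi k+3 .
\end{equation}
If $1\leq k<3/2$, then $\|Df\|<\sqrt{(3\pi+2)^2+2}<11.6<(1+\sqrt6)^2$. If $k\geq3/2$, then $\ell\geq3$ and $\|Df\|<\pi(\ell+1)+3<(2\ell-2)^2$. In both cases Proposition \ref{prop.lower} gives $\htop(f)>\frac12\log\|Df\|$.

By items 2 and 3 of Theorem \ref{thm.large}, every $g$ that is $C^2$-close to $f$ has exactly one m.m.e., and this measure is homoclinically related to the continuation of $o$. That continuation is a fixed point, so the measure is Bernoulli by Theorem \ref{thm.bcs}. Items 1 and 4 give exponential mixing for $f$ and for $g$. This proves Theorem \ref{thm.A}.\qed

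\subsection*{Other equilibrium states}

\begin{proof}[Proof of Corollary \ref{cor.eq}]
1. Equilibrium states exist because the entropy is upper semicontinuous \cite{newhouse}, and almost every ergodic component of one is again one. If $\mu$ is an ergodic equilibrium state, then comparison with $\mu_k$ gives
\[
h_\mu(f)\geq\htop(f)-(\sup\varphi-\inf\varphi)>\log d .
\]
Theorems \ref{thm.B} and \ref{thm.bcs} give uniqueness and the Bernoulli property. The last assertion follows from Proposition \ref{prop.lower}, since $2\ell-2>4k-4$.

2. By Pesin \cite{pesin}, up to a null set $E_k$ is an at most countable union of ergodic components of positive area, and on each of them the entropy equals $\lambda^+$. The normalized area on each component is thus an equilibrium state of the geometric potential, with entropy larger than $\log d$. By Theorems \ref{thm.B} and \ref{thm.bcs} there is only one component, and it is Bernoulli.
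\end{proof}

\section{Asymptotics of the entropy and of the m.m.e.: proof of Theorem \ref{thm.C}}\label{sec.C}

We now apply Proposition \ref{prop.count} to all saddle periodic orbits. Fix $M\geq1$. Cut each of the four intervals $[i,i+1)$ of $\R/4\Z$ into $M$ intervals, on each of which $\sin(\pi x/2)$ varies by $1/M$. Call the resulting partition $\mathcal P_M$. Its $4M$ elements have equal mass for the probability measure $\rho$ given, in the original coordinate, by $\frac\pi2|\cos2\pi x|\,dx$. Their diameters tend to $0$ as $M\to+\infty$.

The \textbf{itinerary} of a point of $\Per_N$ is the word $\omega\in\mathcal P_M^N$ such that $x_n\bmod4$ lies in $\omega_n$ for $1\leq n\leq N$. We put $\omega_0=\omega_N$.

\begin{proposition}\label{prop.words}
Let $k\geq5/4$ and $N\geq3$. Each word is the itinerary of at most $(k/M+4)^N$ points of $\Per_N$.
\end{proposition}

\begin{proof}
Fix a word $\omega$. Lift each point with itinerary $\omega$ to the orbit with $x_0,x_1\in[0,4)$, and write $x_{n+N}=x_n+\tau_n$. Put
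\[
i_n=\lfloor x_n\rfloor,\qquad D_n=i_{n-1}-2i_n+i_{n+1}.
\]
The sequence $(D_n)$ is $N$-periodic. The word determines $i_0$, $i_1$ and every $i_n$ modulo $4$, hence every $D_n$ modulo $4$. The vector $D=(D_1,\dots,D_N)$ then determines the whole sequence $(i_n)$, and also $\tau$. By \eqref{eq.rec},
\begin{equation}\label{eq.D}
\left|D_n-\kappa\sin\frac{\pi x_n}2\right|<2 .
\end{equation}
So $D_n$ lies in an interval of length $\kappa/M+4$ determined by $\omega_n$, and it can take at most $k/M+2$ values.

The sequence $J_n=[i_n,i_n+1]$ is tight and consists of short intervals. Let $\widehat J$ be the block of Lemma \ref{lem.completion}. By Proposition \ref{prop.count}, at most $\prod_{n=1}^N\#(\widehat J_n\cap2\Z)$ of our points share a given vector $D$.

Since $d=2$, each $\widehat J_n$ has length at most $2$. So the $n$-th factor is $1$ unless $\widehat J_n=[e-1,e+1]$, where $e$ is the odd endpoint of $J_n$. In that case the factor is $2$, and by tightness $e$ is not a wall for
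\[
S_n(\widehat J)\subset[\,i_{n-1}+i_{n+1}-2,\ i_{n-1}+i_{n+1}+4\,].
\]
The class of $e$ modulo $4$ is determined by $\omega_n$.
\begin{itemize}
\item If $e\equiv1$, then $2i_n+\kappa\leq2e+\kappa<i_{n-1}+i_{n+1}+4$. With \eqref{eq.D} this gives $\kappa-4<D_n<\kappa+2$.
\item If $e\equiv3$, then $i_{n-1}+i_{n+1}-2<2e-\kappa\leq2i_n+2-\kappa$. With \eqref{eq.D} this gives $-\kappa-2<D_n<4-\kappa$.
\end{itemize}
In either case, at most two values of $D_n$ allow the $n$-th factor to be $2$. Summing over $D$, we get at most $\bigl((k/M+2)+2\bigr)^N$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
1. The lower bound follows from Proposition \ref{prop.lower}. For $k\geq5/4$, Proposition \ref{prop.words} with $M=1$ gives $\#\Per_N\leq(4k+16)^N$. By \eqref{eq.periodic}, every horseshoe has entropy at most $\log(4k+16)$, and by Theorem \ref{thm.katok} so does $f$. For $k<5/4$ the upper bound follows from Ruelle's inequality and \eqref{eq.norm}.

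2. Fix a continuous function $\psi$ on the torus and $\varepsilon>0$, and put $a=\int\psi\,d(\rho\times\rho)$. Choose $M$ so that $\psi$ varies by less than $\varepsilon$ on each product of two elements $\alpha,\beta\in\mathcal P_M$. Let $\bar\psi(\alpha,\beta)$ be the $(\rho\times\rho)$-mean of $\psi$ on $\alpha\times\beta$. The average of $\bar\psi$ over all pairs is $a$.

Let $N\geq4$ be even, and let $\omega$ be uniformly distributed in $\mathcal P_M^N$. According to the parity of $n$, the sum $\sum_{n=1}^N\bar\psi(\omega_n,\omega_{n-1})$ splits into two sums, each made of $N/2$ independent bounded variables with mean $a$. By Hoeffding's inequality, it differs from $Na$ by more than $N\varepsilon$ for at most $4e^{-cN}(4M)^N$ words. Here $c>0$ depends neither on $N$ nor on $k$. By Proposition \ref{prop.words},
\begin{equation}\label{eq.ld}
\#\Bigl\{p\in\Per_N:\ \Bigl|\frac1N\sum_{n=1}^N\psi(f^n(p))-a\Bigr|>2\varepsilon\Bigr\}\leq4e^{-cN}(4k+16M)^N .
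\end{equation}

Take $k$ so large that $e^{-c}(4k+16M)<4k-4$, and suppose that $|\int\psi\,d\mu_k-a|>2\varepsilon$. By item 1 and Theorem \ref{thm.katok}, there is a horseshoe with entropy larger than $\log(4k-4)$ on which every ergodic measure satisfies the same inequality. By \eqref{eq.periodic}, it has more periodic points than \eqref{eq.ld} allows. Hence $|\int\psi\,d\mu_k-a|\leq2\varepsilon$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.dim}]
By Young's formula \cite{young} and Ruelle's inequality,
\[
\dim_H(\mu_k)=\frac{2\,h_{\mu_k}(f_k)}{\lambda^+(\mu_k)}\leq2 .
\]
Suppose that equality holds along a sequence $k\to+\infty$. For these $k$, the measure $\mu_k$ is an equilibrium state of the geometric potential.

By \cite{slij}, the set where $\lambda^+<\frac12\log(2\pi k+4)$ has area $O(1/\log k)$. So the area of $E_k$ tends to $1$. As in the proof of Corollary \ref{cor.eq}, the normalized area on $E_k$ is an ergodic equilibrium state of the geometric potential with entropy larger than $\log 2$. By Theorems \ref{thm.B} and \ref{thm.bcs}, it equals $\mu_k$. Thus $\mu_k$ converges to the area along the sequence, which contradicts item 2 of Theorem \ref{thm.C}.
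\end{proof}

\end{document}
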